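\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.3in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\begin{document}

\title{Killers and capacity preserving homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently high dimension, we construct a compactly supported homeomorphism of $\R^{2n}$ which preserves the spectral capacity of all open sets and maps a set of measure zero onto a set of positive measure. This gives a negative answer to the question of whether capacity preserving homeomorphisms must preserve volume.
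\end{abstract}

\maketitle

\section{Introduction}

A symplectic capacity assigns a number in $[0,\infty]$ to each open subset of $\R^{2n}$. It is monotone under inclusion, invariant under symplectomorphisms of $\R^{2n}$, scales like an area, and equals $\pi r^2$ on the ball and on the cylinder of radius $r$. Ekeland and Hofer \cite{EH} showed that a diffeomorphism which preserves a capacity is symplectic or anti-symplectic. Their hypothesis involves no derivatives, and so it is one of the standard candidates for the definition of a symplectic homeomorphism.

The purpose of this article is to show that such a homeomorphism can change volume; see Theorem \ref{theo_main}.

Our method involves functions which resemble, and are named after, Seyfaddini's spectral killers \cite{Se}. A killer is a function supported in a thin shell. Seyfaddini adds one to each of many disjoint balls, which cuts the balls off from their surroundings. He deduces that a Hamiltonian supported in their union costs as much as the largest ball, rather than the sum of all of them. We show that, in high dimensions, the killers of a fine grid cost almost nothing even in Hofer's metric; see Theorem \ref{theo_killer}. This allows us to repeat the cutting infinitely often, until a definite amount of volume is carried by a Cantor set which spectral invariants cannot see.

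\subsection{Capacity preserving homeomorphisms}
Let $c(H)$ denote Viterbo's spectral invariant \cite{Vit92} of a continuous, compactly supported Hamiltonian $H:[0,1]\times\R^{2n}\to\R$; see Section \ref{sec:prelim}. The \emph{spectral capacity} of an open set $U$ is
$$c(U)=\sup\{c(H): \supp H\subset[0,1]\times U\}.$$
It is a capacity in the above sense \cite{Vit92}. The following question is raised in the discussions of symplectic homeomorphisms in \cite[\S 2.2]{HZ} and \cite[\S 12.2]{MS}.

\begin{question}\label{que}
Suppose that a homeomorphism of $\R^{2n}$ preserves some capacity on all open sets. Must it preserve Lebesgue measure?
\end{question}

The answer is positive for Lipschitz homeomorphisms, because the theorem of Ekeland and Hofer applies at every point of differentiability. It is also positive if the capacity is the Gromov width, which bounds volume from below. Homeomorphisms preserving spectral data are studied in \cite{Vit22}. We know of no earlier example of one which is not volume preserving.

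\begin{theo}\label{theo_main}
Let $n\geq 10^{15}$. There is a compactly supported homeomorphism $h$ of $\R^{2n}$ with the following properties.
\begin{enumerate}
\item $c(H\circ h)=c(H)$ for every continuous, compactly supported Hamiltonian $H$. Consequently, $c(h(U))=c(U)$ for every open set $U$.
\item $h$ maps a compact set of measure zero onto a set of positive measure.
\end{enumerate}
\end{theo}

The example also separates the competing definitions of a symplectic homeomorphism.

\begin{corol}\label{corol}
For $n\geq10^{15}$, a homeomorphism which preserves the spectral capacity need not preserve the Gromov width, and need not be a uniform limit of symplectic diffeomorphisms.
\end{corol}

\begin{remark}
We have not tried to optimize the bound on $n$, and we make no claim in lower dimensions. The proof applies to every invariant with the four properties listed in Proposition \ref{prop_spec}. We do not know whether $h$ preserves the Hofer--Zehnder capacity or the displacement energy.
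\end{remark}

\subsection{Killers}
Write the points of $\R^{2m}$ as $z=(z_1,\dots,z_m)$, with $z_i\in\R^2$. For $\delta>0$ let
$$\Gamma_\delta=(\delta\Z\times\R)\cup(\R\times\delta\Z),\qquad W_\delta=\{z: z_i\in\Gamma_\delta\text{ for some }i\}.$$
A \emph{$\delta$-cube} is the closure of a component of $\R^{2m}\setminus W_\delta$. A number is \emph{dyadic} if it is a negative power of $2$.

A \emph{killer of mesh $\delta$} is a smooth, compactly supported function $g:\R^{2m}\to[-1,1]$ such that
\begin{enumerate}
\item $\supp g$ is disjoint from $W_{2\delta}$,\item for some $i$, we have $\dist(z_i,\Gamma_\delta)\leq\delta^{3/2}$ on $\supp g$.
\end{enumerate}
Thus $g$ lives in disjoint cubes, and in thin walls within each of them.

Let $X$ be a compact set containing the support of a function $g$. We say that $g$ is \emph{$r$-cheap near $X$} if there is a smooth family of Hamiltonians $S^\tau$, $\tau\in[0,1]$, supported in the $r$-neighborhood of $X$, such that
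$$S^0=0,\qquad |S^\tau|\leq r,\qquad \phi^1_{S^\tau}=\phi^\tau_g .$$

\begin{theo}\label{theo_killer}
Let $m\geq10^{15}-1$. There exist $\alpha,\delta_0>0$ such that, for dyadic $\delta\leq\delta_0$, every killer of mesh $\delta$ is $\delta^\alpha$-cheap near its support.
\end{theo}

We will deduce Theorem \ref{theo_main} from Theorem \ref{theo_killer} in Section \ref{sec:main}, and prove Theorem \ref{theo_killer} in Section \ref{sec:killer}.

\begin{remark}
Theorem \ref{theo_killer} is a high-dimensional phenomenon. For $m=1$, it would yield a Hofer--Cauchy sequence which converges uniformly to the identity and whose Calabi invariants stay away from zero. This is ruled out by the link spectral invariants of \cite{CGHMSS}; see also \cite{PS}.
\end{remark}

\begin{remark}
Lemma \ref{lem_cyl} parallels the maximum bound of \cite{Se}, but not its Floer-theoretic computation; for later developments of that bound see \cite{HLS,Ta}. Several ingredients are borrowed.
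\begin{itemize}
\item Spreading a flow over disjoint copies of its support is Sikorav's trick \cite{Si}. Replacing a map by a commutator goes back to \cite{EP}.
\item Regions under graphs were introduced by Lalonde and McDuff \cite{LM2}. Edtmair \cite{Ed} moves them by cutting off suspensions, as we do.
\item Separating sheets by means of an extra planar factor is the lifting step of symplectic folding \cite{LM1}; see also \cite{Gu}. Products of grids appear in \cite{OS}.
\item Passing the Calabi invariant down to ever smaller scales is an idea from Le Roux's work on fragmentation \cite{LR}.
\end{itemize}
\end{remark}

\section{Preliminaries}\label{sec:prelim}

Each planar factor carries the form $dx\wedge dy$, and Hamilton's equations are $\dot x=\partial_yH$, $\dot y=-\partial_xH$. The flows $\phi^t_H\phi^t_G$ and $(\phi^t_H)^{-1}$ are generated by
$$H\#G(t,z)=H(t,z)+G(t,(\phi^t_H)^{-1}z),\qquad \bar H(t,z)=-H(t,\phi^t_Hz).$$
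In particular, sup norms are subadditive under composition of flows. We say that two functions \emph{commute} if their Poisson bracket vanishes.

\subsection*{Spectral invariants}
The displacement energy $e(S)$ of a compact set $S$ is the infimum of $\int_0^1(\max G_t-\min G_t)\,dt$ over the compactly supported $G$ with $\phi^1_G(S)\cap S=\emptyset$. The following facts are proved in \cite{Vit92}; see also \cite{FS}.

\begin{prop}\label{prop_spec}
For smooth, compactly supported Hamiltonians on $\R^{2n}$:
\begin{enumerate}
\item $|c(H)-c(G)|\leq\|H-G\|_\infty$.
\item $c(H\#G)\leq c(H)+c(G)$.
\item $c(H\circ\psi)=c(H)$ for every compactly supported Hamiltonian diffeomorphism $\psi$.
\item $c(H)\leq e(S)$ if $H$ is supported in $[0,1]\times S$.
\end{enumerate}
\end{prop}

By (1), $c$ extends to continuous Hamiltonians. By a cut-off argument, (3) also holds for time-one maps of complete Hamiltonian flows without compact support.

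\subsection*{Suspensions}
Equip $\R^2\times\R^{2k}$ with coordinates $(p,t,z)$ and the form $dp\wedge dt+\omega$. Let $H(t,z)$ be constant in $z$ outside a compact set, with value $H(t,\infty)$. Its \emph{suspension} is the symplectomorphism
$$\Phi_H(p,t,z)=\big(p+H(t,\phi^t_Hz),\,t,\,\phi^t_Hz\big).$$
Given a smooth family $H^\tau$, define $A^\tau(t,z)$ by
\begin{equation}\label{eq:A}
A^\tau(t,\phi^t_{H^\tau}z)=\int_0^t\partial_\tau H^\tau(s,\phi^s_{H^\tau}z)\,ds .
\end{equation}
Then $A^\tau(t,\cdot)$ generates $\tau\mapsto\phi^t_{H^\tau}$, and $\partial_tA^\tau=\partial_\tau H^\tau+d_zH^\tau(X_{A^\tau})$; see \cite{Ba}. Hence $A^\tau$, viewed as a function of $(p,t,z)$, generates the isotopy $\tau\mapsto\Phi_{H^\tau}\Phi_{H^0}^{-1}$. This isotopy carries the graph $\{p=H^0\}$ to the graph $\{p=H^\tau\}$.

If, for some $t$, neither $\phi^t_{H^\tau}$ nor $\int_0^tH^\tau(s,\infty)\,ds$ depends on $\tau$, then $A^\tau(t,\cdot)=0$.

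\section{Proofs of Theorem \ref{theo_main} and Corollary \ref{corol}}\label{sec:main}

In this section we assume Theorem \ref{theo_killer}. We set $m=n-1$ and use coordinates $(p,t,z)$ on $\R^{2n}=\R^2\times\R^{2m}$. We will need two lemmas. The first is a version, for thin cylinders, of the principle that disjoint cells cost their maximum.

\begin{lemma}\label{lem_cyl}
Let $F$ be a continuous, compactly supported Hamiltonian on $\R^{2n}$, and let $\eps>0$. There is $\rho>0$ with the following property. Let $A\subset\R^2$ be a finite union of disjoint closed squares of side at most $\rho$. If $F'$ is continuous, compactly supported, and equal to $F$ wherever $z_1\notin A$, then $|c(F')-c(F)|\leq\eps$.
\end{lemma}

\begin{proof}
Enlarge the squares slightly to disjoint closed squares of side at most $2\rho$, with union $A^+$. An area preserving diffeomorphism of the plane places these in discs of area $5\rho^2$ which are far from one another. The discs can then be displaced simultaneously by a sum of disjointly supported Hamiltonians, each of size $O(\rho^2)$. Hence every compact subset of $\{z_1\in A^+\}$ has displacement energy $O(\rho^2)$, whatever the number of squares.

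Choose a smooth map of the plane which is constant on each square of $A^+$ and moves points by $O(\rho)$. Apply it to the variable $z_1$ in a smooth approximation of $F$. For small $\rho$, we obtain a smooth $\tilde F$, within $\eps/4$ of $F$, whose flow preserves $\{z_1\in A^+\}$.

Let $D$ be smooth, compactly supported in $\{z_1\in A^+\}$, and within $\eps/4$ of $F'-F$. Then $\tilde F+D=\tilde F\#D'$, where $D'_t=D_t\circ\phi^t_{\tilde F}$. Both $D'$ and $\overline{D'}$ are supported in $\{z_1\in A^+\}$. Proposition \ref{prop_spec} gives $|c(\tilde F+D)-c(\tilde F)|=O(\rho^2)$, and therefore $|c(F')-c(F)|\leq\frac34\eps+O(\rho^2)$.
\end{proof}

The second lemma says that a plateau can be cut into arbitrarily small ones at a cost which does not depend on how small they are.

For small dyadic $\delta$, fix a $\delta\Z^2$-periodic function $u_\delta:\R^2\to[0,1]$ which vanishes within $\delta^2$ of $\Gamma_\delta$ and equals $1$ at distance at least $2\delta^2$ from it. If $X$ is a finite union of $\delta$-cubes, let $P_{\delta,X}$ be equal to $\prod_iu_\delta(z_i)$ on $X$ and to zero elsewhere. This smooth function equals $1$ on
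$$Y_{\delta,X}=\{z\in X:\dist(z,W_\delta)\geq2\delta^2\}.$$

\begin{lemma}\label{lem_sub}
There is a constant $C_0$ such that the following holds for all small dyadic $\delta$ and all dyadic $\lambda\leq\delta^2$ and $\delta'\leq\lambda^2$. Let $X$ be a finite union of $\delta$-cubes. Take the $\lambda$-cubes contained in $\Int Y_{\delta,X}$, move all their faces inward by $2\lambda^2$, and let $X'$ be the union of the resulting cubes. Then $P_{\delta,X}-P_{\delta',X'}$ is $C_0\delta^\alpha$-cheap near $X$.
\end{lemma}

\begin{proof}
Write $f\sim_rg$ if there is a family $S^\tau$ as in the definition of $r$-cheapness near $X$, but with $\phi^1_{S^\tau}=\phi^\tau_f\phi_g^{-\tau}$. This relation is symmetric, and $f\sim_rg\sim_{r'}g'$ implies $f\sim_{r+r'}g'$. If $f$ and $g$ commute, it means that $f-g$ is $r$-cheap. Similarly, costs add up in a sum of commuting cheap functions.

Choose a smooth $v:\R^2\to[0,1]$ which vanishes within $3\delta^2$ of $\Gamma_{\delta/2}$ and equals $1$ at distance at least $4\delta^2$ from it. Let $R=\prod_iv(z_i)$ on $X$, and $R=0$ elsewhere. Both $u_\delta$ and $u_{\delta/2}$ equal $1$ near $\supp v$, so each of them commutes with $v$. For $u=u_\delta$ or $u=u_{\delta/2}$ we have
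$$\prod_iu(z_i)-\prod_iv(z_i)=\sum_{i=1}^m\Big(\prod_{k<i}v(z_k)\Big)\,(u-v)(z_i)\,\Big(\prod_{k>i}u(z_k)\Big).$$
Restricted to $X$, the summands are commuting killers of mesh $\delta/2$. By Theorem \ref{theo_killer},
$$P_{\delta,X}\sim_{m\delta^\alpha}R\sim_{m\delta^\alpha}P_{\delta/2,X}.$$
Iterating and summing a geometric series, we get $P_{\delta,X}\sim_{C\delta^\alpha}P_{\delta',X}$, with $C$ independent of $\delta'$.

Consider a $\delta'$-cube of $X$ which is not in $X'$. For some $i$, it is contained either in $\{\dist(z_i,\Gamma_\delta)\leq3\delta^2\}$ or in $\{\dist(z_i,\Gamma_\lambda)\leq2\lambda^2\}$. Hence $P_{\delta',X}-P_{\delta',X'}$ is a sum of $2m$ disjointly supported killers of mesh $\delta$ or $\lambda$. It follows that $P_{\delta,X}\sim_{C_0\delta^\alpha}P_{\delta',X'}$. These two functions commute, because the first equals $1$ near $X'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_main}]
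The plan is as follows. We construct nested families of boxes in $(t,z)$-space, and plateau functions $f_j$ on them which decrease to the indicator function of a Cantor set of positive measure. The homeomorphism opens a thin slab over each box into a region which contains the region under the graph of $f_j$. Lemma \ref{lem_sub} lets us pass symplectically from one generation of boxes to the next, so that in the end all the new volume lies in a Cantor set.

\step{Step 1: The boxes.}
Put $w_j=20^{-j}$. Generation $j$ consists of the following data, chosen in the order listed.
\begin{enumerate}[(i)]
\item Finitely many disjoint closed intervals $I\subset[0,1]$. The interior of each contains two disjoint closed intervals $J$ and $J^*$, with $J^*$ to the right of $J$.
\item Finitely many disjoint closed cubes $Q\subset[0,1]^{2m}$, whose projections to the $z_1$-plane are pairwise equal or disjoint. The interior of each contains a smaller cube. We denote the union of the smaller cubes by $X_j$.
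\item A number $\eps_j>0$ such that $2\eps_j/|J^*|\leq w_j/20$ for every $J^*$, and such that the closed $\eps_j$-neighborhood of $X_j$ lies in the interior of $\bigcup Q$.
\item A smooth function $\beta_j:\R\to[0,1]$, equal to $1$ on $\bigcup J$. Its support lies in the interior of $\bigcup I$, to the left of $J^*$ in each $I$, and exceeds $\bigcup J$ by a set of length at most $\eps_j/4$.
\item A small dyadic $\delta_j$ such that $X_j$ is a union of $\delta_j$-cubes and $C_0\delta_j^\alpha\leq\eps_j/2$.
\end{enumerate}
We set $P_j=P_{\delta_j,X_j}$, $Y_j=Y_{\delta_j,X_j}$ and $f_j(t,z)=\beta_j(t)P_j(z)$. The sets $I\times Q$ are the \emph{boxes} of generation $j$, and $C_j$ is their union. We will maintain the inequality
\begin{equation}\label{eq:mass}
\Big|\bigcup J\Big|\cdot\vol(Y_j)>\frac12 .
\end{equation}
Generation $0$ has the single box $[0,1]\times[0,1]^{2m}$, and its remaining data are chosen so that \eqref{eq:mass} holds.

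Along with generation $j$ we construct a symplectomorphism $E_j$ of $\R^{2n}$, starting with $E_0=\Id$. Suppose that both are given. Fix $\eta\in(0,2^{-j})$ such that $E_j$ maps each subset of $[-1,2]\times[0,1]^{2m+1}$ of diameter at most $\eta$ to a set of diameter at most $2^{-j}$.

For each $J$ of generation $j$, consider the open rectangle
$$R_J=(-w_j/2,\,1+w_j/2)\times\Int J$$
in the $(p,t)$-plane. For large $k$, it contains $k$ disjoint open squares of area $(1+w_j/2)|J|/k$ and of diameter less than $\eta/2$. Choose $k$ disjoint closed intervals $I'\subset\Int J$ of equal length, less than $\eta$. These are the intervals of generation $j+1$. The rectangles
$$R_{I'}=[-w_j/10,\,1+w_j/10]\times I'$$
have smaller area than the squares. So there is a Hamiltonian diffeomorphism $d_J$, compactly supported in $R_J$, which maps each of them into one of the squares.

Next, choose a dyadic $\lambda\leq\delta_j^2$ such that $\lambda$-cubes have diameter less than $\eta/2$. The cubes $Q'$ of generation $j+1$ are the $\lambda$-cubes contained in $\Int Y_j$, with their faces moved inward by $\lambda^2$. Moving the faces by $2\lambda^2$ instead gives $X_{j+1}$. Complete the data, taking $\delta_{j+1}\leq\lambda^2$.

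In all these choices the loss of measure can be made as small as we wish. We make it so small that \eqref{eq:mass} persists and
$$\int(\beta_j-\beta_{j+1})\,dt\leq\eps_j/2.$$
Note that $0\leq f_{j+1}\leq f_j$, and that $f_j=1$ near $C_{j+1}$.

\step{Step 2: A contractible loop.}
Let $I$ be an interval of generation $j$. The function
$$g_I=\int_I(f_j-f_{j+1})\,dt=\Big(\int_I\beta_{j+1}\Big)(P_j-P_{j+1})+\Big(\int_I(\beta_j-\beta_{j+1})\Big)P_j$$
is a sum of two commuting terms. The first is $\eps_j/2$-cheap near $X_j$ by Lemma \ref{lem_sub}. The second is $\eps_j/2$-cheap because it is bounded by $\eps_j/2$. Thus $g_I$ and $-g_I$ are $\eps_j$-cheap near $X_j$.

Take a family as in the definition for $-g_I$, and reparametrize time so that it acts during $J^*$. Doing so for every $I$, we obtain Hamiltonians $S_j^\tau$, supported in $\bigcup J^*\times\Int Q$, with $S_j^0=0$ and $|S_j^\tau|\leq w_j/20$. The flow of
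$$G_j^\tau=\tau(f_j-f_{j+1})+S_j^\tau$$
returns to the identity at the end of each $I$. Let $\Phi_j^\tau$ be the suspension of $G_j^\tau$, and let $\Lambda_j^\tau(t,z)=(t,\phi^t_{G_j^\tau}z)$. We omit the superscript when $\tau=1$. The map $\Lambda_j^\tau$ and the function $A^\tau$ of \eqref{eq:A} are supported in $C_j$.

For later use we record that, for all $j$ and $k$,
\begin{equation}\label{eq:inv}
\Lambda_j^\tau\text{ preserves $f_k$ and each box of generation $k$.}
\end{equation}
For $k<j$ this holds because $C_j$ lies inside the boxes of generation $k$, in the region where $f_k=1$. For $t\in\supp\beta_j$, the map $\phi^t_{G_j^\tau}$ is a composition of flows of $P_j$ and $P_{j+1}$. These flows preserve every $P_k$ and every cube of every generation. This gives the claim for $k\geq j$.

\step{Step 3: The map $E_{j+1}$.}
Let $\varrho:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,w_j/4]$ and to $1$ on $[w_j/2,\infty)$. Let $\kappa_j$ be the time-one map of the $\tau$-dependent Hamiltonian $\varrho(p-f_{j+1})A^\tau$. Its vector field is bounded, so the flow is complete. By \eqref{eq:inv} and the inequality $G_j^\tau\geq-w_j/20$, the map $\Phi_j^\tau$ lowers $p-f_{j+1}$ by at most $w_j/20$. Therefore
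\begin{equation}\label{eq:kappa}
\kappa_j=\Phi_j\ \text{ on }\{p\geq f_{j+1}+\tfrac9{10}w_j\},\qquad
\kappa_j=\Id\ \text{ on }\{p\leq f_{j+1}+\tfrac14w_j\}.
\end{equation}

Multiply the Hamiltonians generating the maps $d_J$ by a function of $z$ which is supported in $\Int Y_j$ and equals $1$ near the cubes $Q'$. We obtain a Hamiltonian diffeomorphism $D_j$, supported in $\bigcup R_J\times Y_j$, such that each set $D_j(R_{I'}\times Q')$ has diameter at most $\eta$.

Both $\kappa_j$ and $D_j$ are the identity outside $\R\times C_j$, and they preserve each component of this set. We put $E_{j+1}=E_jD_j\kappa_j$. This completes the induction.

\step{Step 4: The limit of the loops.}
By \eqref{eq:inv}, the maps $\Lambda_j\cdots\Lambda_k$ and $\Lambda_j\cdots\Lambda_{k'}$, for $k'>k$, agree outside $C_{k+1}$ and preserve each of its boxes. The diameters of these boxes tend to zero. So these maps and their inverses converge uniformly as $k\to\infty$. The limit is a measure preserving homeomorphism $L_j$, which satisfies $L_j=\Lambda_jL_{j+1}$. Define
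$$H_j=f_j+\sum_{i\geq j}S_i\circ(\Lambda_j\cdots\Lambda_{i-1})^{-1}.$$
This function is continuous and supported in $C_j$, and
\begin{equation}\label{eq:H}
|H_j-f_j|\leq w_j/10 .
\end{equation}
By \eqref{eq:inv}, we have $H_j=G_j+H_{j+1}\circ\Lambda_j^{-1}$. Hence the measure preserving homeomorphisms
$$U_j(p,t,z)=\big(p+H_j(L_j(t,z)),\,L_j(t,z)\big)$$
satisfy $U_j=\Phi_jU_{j+1}$. Moreover, $U_j$ is the identity outside $\R\times C_j$.

\step{Step 5: The homeomorphism.}
Let
$$B_j=[-w_j,w_j]\times C_j,\qquad B_j'=\{(p,t,z):(t,z)\in C_j,\ -w_j\leq p\leq w_j+H_j(t,z)\}.$$
Each of these sets has one component over each box. Define a homeomorphism
$$\mu_j:\R^{2n}\setminus B_j\to\R^{2n}\setminus B_j'$$
to be $U_j$ on $\{p>w_j\}$ and the identity elsewhere. We claim that
\begin{equation}\label{eq:comp}
D_j\kappa_j\mu_{j+1}=\mu_j\quad\text{on }\R^{2n}\setminus B_j .
\end{equation}
On $\{p<-w_j\}$ and outside $\R\times C_j$, all four maps are the identity. On $\{p>w_j\}$ we have $\mu_{j+1}=U_{j+1}$, with image $\{p>w_j+H_{j+1}\}$. By \eqref{eq:H} and \eqref{eq:kappa}, $\kappa_j=\Phi_j$ on this image. So $\kappa_j\mu_{j+1}=U_j$ on $\{p>w_j\}$. Finally, $D_j$ is supported in $B'_j$, by \eqref{eq:H}. This proves \eqref{eq:comp}.

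It follows that the compact sets $E_j(B_j')$ are nested. Set $Z=\bigcap B_j$ and $Z'=\bigcap E_j(B'_j)$. By \eqref{eq:comp}, the maps $E_j\mu_j$ fit together to a homeomorphism
$$h_0:\R^{2n}\setminus Z\to\R^{2n}\setminus Z'.$$
Let $b\subset B_j$ and $b'\subset B_j'$ be the components over the same box. The maps $D_i$, $\kappa_i$ and $\mu_i$ with $i\geq j$ preserve the column over this box. So $h_0(b\setminus Z)\subset E_j(b')$, and the correspondence $b\mapsto E_j(b')$ respects inclusions.

The component $b'$ of $B'_{j+1}$ over $I'\times Q'$ lies in $R_{I'}\times Q'$. It is fixed pointwise by $\kappa_j$, by \eqref{eq:kappa} and \eqref{eq:H}. Hence $E_{j+1}(b')=E_jD_j(b')$ has diameter at most $2^{-j}$.

A point of $Z$ is the intersection of a nested sequence of components $b_j\subset B_j$, which form a basis of neighborhoods of the point. We send it to the single point of $\bigcap E_j(b_j')$. This extends $h_0$ to a continuous bijection of $\R^{2n}$. By invariance of domain, the extension is a homeomorphism.

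\step{Step 6: Volume and spectral invariants.}
The set $Z$ lies in $\{p=0\}$, so it has measure zero. On the other hand, $B_j'$ contains $[0,1]\times\bigcup J\times Y_j$. Since $E_j$ preserves volume, \eqref{eq:mass} gives
$$\vol h_0(Z)=\lim_j\vol B_j'\geq\frac12.$$

Let $H$ be continuous and compactly supported. Outside $\R\times C_j$ we have $h_0=E_j$, and so $H\circ h_0=H\circ E_j$ there. The projection of $C_j$ to the $z_1$-plane is a union of disjoint squares whose sides tend to zero. Lemma \ref{lem_cyl}, applied to the fixed Hamiltonian $F=H\circ h_0$, shows that $c(H\circ E_j)\to c(H\circ h_0)$. But $c(H\circ E_j)=c(H)$ for all $j$. Hence $c(H\circ h_0)=c(H)$.

It remains to arrange compact support. The map $h_0$ equals $U_0$ on $\{p>1\}$, and it is the identity on $\{p<-1\}$ and outside $\R\times C_0$. Conjugate it by a translation in $p$ to a map $h_1$ which equals $U_0$ on $\{p>-4\}$ and the identity on $\{p<-6\}$. Then $h=h_1^{-1}h_0$ is compactly supported and preserves spectral invariants. The set $h_0(Z)$ lies in $\{p\geq-1\}$, where $h_1^{-1}=U_0^{-1}$ preserves measure. So $h(Z)$ has positive measure.
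\end{proof}

\begin{proof}[Proof of Corollary \ref{corol}]
A homeomorphism which is a uniform limit of symplectic diffeomorphisms preserves Lebesgue measure, so $h$ is not such a limit.

Suppose that $h$ preserves the Gromov width. For every round ball $B$, the set $h^{-1}(B)$ then contains symplectic balls of radius arbitrarily close to that of $B$. Hence $\vol h^{-1}(B)\geq\vol B$. By Vitali's covering theorem, $\vol U\geq\vol h(U)$ for every open set $U$. This fails for small neighborhoods of $Z$.
\end{proof}

\section{Proof of Theorem \ref{theo_killer}}\label{sec:killer}

The proof has three parts. We first set up a one-sided calculus in which a Hamiltonian may be replaced by a larger one. We then use it to place many disjoint copies of a wall in a region which is not much larger than the wall itself. Finally, Sikorav's trick turns these copies into a two-sided estimate.

Write $\R^{2m}=\R^2\times V$, with coordinates $(p,t)$ on the first factor and $V=\R^{2m-2}$. Let $O=(-4,4)^{2m-2}\subset V$.

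\subsection*{Light functions}
A smooth function $H:[0,1]\times V\to[0,\infty)$ is \emph{admissible} if it vanishes for $t$ near $0$ and $1$, and if $H(t,\cdot)$ is constant outside a fixed compact subset of $O$. A \emph{move} from $H$ to $H'$ is one of the following:
\begin{itemize}
\item an inequality $H\leq H'$;
\item a smooth family of admissible Hamiltonians $H^\tau$ from $H$ to $H'$, admissible uniformly in $\tau$, along which $\phi^1_{H^\tau}$ and $\int_0^1H^\tau(t,\infty)\,dt$ are constant.
\end{itemize}
A \emph{chain} is a finite sequence of moves. Its \emph{height} is the supremum of all the Hamiltonians involved. Set
$$\Omega(H)=\{(p,t,v): 0\leq t\leq1,\ v\in\bar O,\ -1\leq p\leq H(t,v)\}.$$

\begin{lemma}\label{lem_graph}
If there is a chain of height at most $b$ from $H$ to $H'$, then a Hamiltonian diffeomorphism supported in $[-1,b+1]\times[0,1]\times[-5,5]^{2m-2}$ maps $\Omega(H)$ into $\Omega(H')$.
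\end{lemma}

\begin{proof}
It suffices to treat a move of the second kind. The function $A^\tau$ of \eqref{eq:A} vanishes for $t$ near $0$ and $1$, and it does not depend on $v$ outside a compact subset of $O$. Multiply it by a function of $p$ which equals $1$ near $[0,b]$ and is supported in $(-1,b+1)$.

The resulting isotopy preserves $[-1,b+1]\times[0,1]\times\bar O$ and fixes its face $\{p=-1\}$. It still carries the graph of $H$ to the graph of $H'$. Hence it maps $\Omega(H)$ onto $\Omega(H')$. A further cut-off in $v$, equal to $1$ near $\bar O$, gives the required support.
\end{proof}

Fix a smooth function $\beta:[0,1]\to[0,2]$ which vanishes near $0$ and $1$, has integral $1$, and is at least $1$ on $[\frac14,\frac34]$. A smooth function $f\geq0$ with compact support in $O$ is called \emph{$(a,b)$-light} if the following holds. For every $T\geq0$, there is a chain of height at most $b(T+1)$ from $T\beta f$ to $c\beta$, for some constant $c\leq aT+b$.

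\begin{lemma}\label{lem_rules}
Light functions obey the following rules.
\begin{enumerate}
\item If $f\leq1$, then $f$ is $(1,2)$-light. If $f\leq g$ and $g$ is $(a,b)$-light, then so is $f$.
\item Let $f_1,\dots,f_k$ commute pairwise, let $f_i$ be $(a_i,b)$-light, and let $\lambda_i\in[0,1]$. Then $\sum\lambda_if_i$ is $(\sum\lambda_ia_i,\,kb)$-light.
\item Let $0\leq f\leq1$. Let $\psi_1,\dots,\psi_N$ be generated by Hamiltonians which are compactly supported in $O$ and bounded by $1$. Suppose that the functions $f_\nu=f\circ\psi_\nu^{-1}$ have disjoint supports and that their sum is $(a,b)$-light. Then $f$ is $(a/N,\,b+12N)$-light.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. For the other parts we make two observations.

First, admissible Hamiltonians $H_1,\dots,H_k$ can be concatenated, by running $kH_i(kt-i+1,\cdot)$ in the $i$-th of $k$ equal time slots. Moves can then be made in each slot separately, and heights are multiplied by $k$.

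Second, suppose that the functions $g_i\geq0$ commute pairwise; constants are allowed. Then linear interpolation is a move between admissible Hamiltonians $\sum b_i(t)g_i$ and $\sum b'_i(t)g_i$, provided that $\int b_i=\int b_i'$ for all $i$. We call this \emph{rescheduling}.

For (2), reschedule $T\beta\sum\lambda_if_i$ to the concatenation of the Hamiltonians $\lambda_iT\beta f_i$. Run the given chain in each slot, and reschedule the resulting constants.

For (3), reschedule $T\beta f$ to a concatenation of $N$ triples $(0,\frac TN\beta f,0)$, and raise each zero to $\beta$. Let $\psi^s$ be the flow of the Hamiltonian $G$ which generates $\psi_\nu$, and let $s(t)=\int_0^t\beta$. In the three slots of the $\nu$-th triple, use the families
$$\beta\cdot\big(1+\tau G(\tau s(t),\cdot)\big),\qquad \tfrac TN\,\beta\cdot f\circ(\psi^\tau)^{-1},\qquad \beta\cdot\big(1-\tau G(\tau-\tau s(t),\cdot)\big).$$
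They are non-negative. Their time-one maps are $\psi^\tau$, $\psi^\tau\phi_f^{T/N}(\psi^\tau)^{-1}$ and $(\psi^\tau)^{-1}$, whose composition does not depend on $\tau$. So together they form a move.

Now raise the outer slots to $2\beta$, and reschedule everything to $\beta\cdot(\frac TN\sum f_\nu+4N)$. Up to this point, the height is at most $12N(T+1)$. Finish with the given chain for $\frac TN\beta\sum f_\nu$, adding $4N\beta$ to all of its Hamiltonians.
\end{proof}

\subsection*{Separating sheets}
The next lemma supplies the maps $\psi_\nu$. What matters is that the room it needs does not depend on $N$ or on the dimension.

\begin{lemma}\label{lem_stack}
Let $s>0$ and $A=[s,2s]^2+20s\Z^2$. Let $Y_1,\dots,Y_N\subset\R^{2k}$ be closed sets such that no point is within Euclidean distance $7s$ of more than eight of them. Then there are Hamiltonians $G_\nu$ on $\R^2\times\R^{2k}$, with $|G_\nu|\leq16s^2$, such that the sets $\phi^1_{G_\nu}(A\times Y_\nu)$ are pairwise disjoint and contained in $(\R^2\setminus\Gamma_{20s})\times\R^{2k}$. Along the trajectories starting in $A\times Y_\nu$, no coordinate changes by more than $16s$.
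\end{lemma}

\begin{proof}
Choose smooth functions $\chi_\nu:\R^{2k}\to[0,1]$, equal to $1$ within $7s/2$ of $Y_\nu$, supported within $7s$ of $Y_\nu$, and with $|\nabla\chi_\nu|\leq3/(7s)$. Put $c_\nu=\sum_{\mu<\nu}\chi_\mu$. Then $0\leq c_\nu\leq8$ and $|\nabla c_\nu|\leq24/(7s)$.

Let $\xi$ be a smooth $20s$-periodic function with $|\xi|\leq s$ and $\xi(y)=y-3s/2$ on $[s,2s]$. Set
$$G_\nu(x,y,z)=2s\,\xi(y)\,c_\nu(z).$$
Its flow preserves $y$ and $c_\nu$. On $A\times Y_\nu$, the time-one map therefore has the form
$$(x,y,z)\mapsto(x+2s\,c_\nu(z'),\,y,\,z'),\qquad |z'-z|\leq\frac{24}7s<\frac72s.$$
The first two coordinates of the image lie in $([s,18s]\times[s,2s])+20s\Z^2$, which misses $\Gamma_{20s}$.

Suppose that the images for $\mu<\nu$ share a point $(x',y,z')$. Then $\chi_\mu(z')=1$, and so $1\leq c_\nu(z')-c_\mu(z')\leq8$. Thus two points of $[s,2s]+20s\Z$ differ by a number in $[2s,16s]$. This is impossible.
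\end{proof}

\subsection*{Many copies of a wall}
Write the points of $V$ as $(\zeta,z)$, with $\zeta\in\R^2$ and $z=(z_1,\dots,z_d)$, where $d=m-2$. Below, $C$ denotes constants which depend only on $m$.

\begin{prop}\label{prop_copies}
Let $K$ be a sufficiently large integer, and put $\sigma=64^{-K}$ and $N=2^{K-16}$. There is a positive integer $T\leq C^K$ with the following property. Let $\Sigma$ be a compact subset of
$$\{(\zeta,z)\in(-1,1)^{2m-2}:\ \dist(\zeta,\Gamma_\sigma)\leq\tfrac12 8^{-K}\sigma,\ \ z_1\notin\Gamma_{2\sigma}\}.$$
Then there are $N$ Hamiltonian diffeomorphisms, compactly supported in $(-C^K,C^K)^{2m}$, which map $[0,T]\times[\frac14,\frac34]\times\Sigma$ to pairwise disjoint subsets of $[0,T]\times[0,1]\times\bar O$.
\end{prop}

\begin{proof}
Fix a smooth function $\theta:\R^2\to[0,1]$, supported in $(-2,2)^2$ and within $8^{-K}\sigma$ of $\Gamma_\sigma$. We require $\theta=1$ at the points of $[-1,1]^2$ which are within $\frac128^{-K}\sigma$ of $\Gamma_\sigma$.

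For $0\leq k\leq K$, set $\rho_k=2-k/K$. Let $\mathcal F(k,l,s)$ be the set of functions $\theta(\zeta)u(z)$, where $u$ is smooth, takes values in $[0,1]$, and has compact support in
$$\{z\in[-\rho_k,\rho_k]^{2d}: z_l\notin\Gamma_s\}.$$
Put
$$e=d-1,\qquad N_0=32000,\qquad a_k(s)=12800\cdot2^{-k}\,\frac s\sigma,$$
and define
$$b_0=400\,(2+12\cdot8^K),\qquad b_k=(400+e)(b_{k-1}+12N_0).$$
We will prove the following statement by induction on $k$.

\medskip
\noindent\emph{Claim. If $8^{k-K}\sigma\leq s\leq2\cdot20^{K-k}\sigma$ and $1\leq l\leq d$, then every function in $\mathcal F(k,l,s)$ is $(a_k(s),b_k)$-light.}
\medskip

All scales $s$ which occur are at most $2(20/64)^K$. We take $K$ so large that $50s\leq1/K$ for all of them. The maps $\psi_\nu$ used below are compositions of a translation by $O(s+\sigma)$ with a map from Lemma \ref{lem_stack}. The relevant trajectories stay in $[-3,3]^{2m-2}$. So we may cut the Hamiltonians off inside $O$, and for large $K$ they are then bounded by $1$, as Lemma \ref{lem_rules}(3) requires.

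The squares of the grid $\Gamma_s$ fall into $400$ classes modulo $20s\Z^2$. A translation by at most $20s$ in each coordinate takes any given class to the set $A$ of Lemma \ref{lem_stack}. Accordingly, a function supported in $\{z_l\notin\Gamma_s\}$ is a sum of $400$ disjointly supported \emph{parts}, one for each class.

\step{Step 1: The case $k=0$.}
If $s\geq\sigma/32$, then $a_0(s)\geq1$ and Lemma \ref{lem_rules}(1) applies. Otherwise let $N'=\lfloor\sigma/(16s)\rfloor$, so that $\sigma/(32s)\leq N'\leq8^K$. Consider the sets
$$Y_\nu=\supp\theta+\frac{\nu\sigma}{N'}(1,1),\qquad 1\leq\nu\leq N'.$$
A point within $7s$ of $Y_\nu$ is within $8s\leq\sigma/(2N')$ of the corresponding translate of $\Gamma_\sigma$. This can happen for at most four values of $\nu$.

Translate, and apply Lemma \ref{lem_stack} in the variables $(z_l,\zeta)$. Each part of our function then has $N'$ disjoint copies, whose sum is at most $1$. By Lemma \ref{lem_rules}, each part is $(1/N',\,2+12N')$-light. Their sum is $(400/N',b_0)$-light, and $400/N'\leq a_0(s)$.

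\step{Step 2: Cutting along a finer grid.}
Let $k\geq1$ and $\theta u\in\mathcal F(k,l,s)$. Put $\eta=s/(40N_0)$. Choose smooth functions $v,q,\chi:\R^2\to[0,1]$ as follows.
\begin{itemize}
\item $v=1$ on the projection of $\supp u$ to the $z_l$-plane, and $\supp v$ misses $\Gamma_s$.
\item $q=0$ near $\Gamma_{s/8}$, and $q=1$ at distance at least $\eta$ from $\Gamma_{s/8}$.
\item $\chi=1$ on a square which contains $[-\rho_k,\rho_k]^2$ and has its sides on $\Gamma_{s/8}$, and $\chi$ drops to zero inside the region where $q$ vanishes. In particular, $\chi$ and $q$ commute.
\end{itemize}
We take $v$ and $\chi$ to be supported in $[-\rho_k-s,\rho_k+s]^2$.

Let $\lambda:\R\to[0,1]$ be smooth, equal to $1$ on $[0,e/2]$ and to $0$ on $[2e/3,\infty)$. Set
$$F=\theta(\zeta)\,v(z_l)\prod_{i\neq l}\chi(z_i),\qquad F_0=F\cdot\lambda\Big(\sum_{i\neq l}q(z_i)\Big),\qquad F_i=F\cdot q(z_i)\quad(i\neq l).$$
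At each point, the sum $\sum_{i\neq l}q(z_i)$ is either at most $e/2$ or at least $e/2$. Hence
\begin{equation}\label{eq:cut}
\theta u\leq F\leq F_0+\frac2e\sum_{i\neq l}F_i .
\end{equation}
The $400$ parts of $F_0$ and the $e$ functions $F_i$ all commute with each other. Moreover, $F_i\in\mathcal F(k-1,i,s/8)$. By induction, $F_i$ is $(a_{k-1}(s/8),b_{k-1})$-light.

\step{Step 3: The term $F_0$.}
This is the only place where the dimension has to be large. Let $Y\subset\R^{2e}$ be the closed set of points $(z_i)_{i\neq l}$ for which at least $e/3$ of the $z_i$ are within $\eta$ of $\Gamma_{s/8}$. The support of $F_0$ projects into $Y$. For $1\leq\nu\leq N_0$, let
$$Y_\nu=Y+\frac{\nu s}{8N_0}(1,\dots,1),\qquad\Gamma^\nu=\Gamma_{s/8}+\frac{\nu s}{8N_0}(1,1).$$

Suppose that a point is within $7s$ of $Y_\nu$. It differs from a point of $Y_\nu$ by more than $\eta$ in at most $(7s/\eta)^2=(280N_0)^2$ of the planar factors. Since
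$$e=m-3\geq12\,(280N_0)^2,$$
at least $e/4$ of its planar coordinates are within $2\eta$ of $\Gamma^\nu$. On the other hand, $2\eta<s/(16N_0)$. So a point of the plane is within $2\eta$ of at most two of the grids $\Gamma^\nu$. Counting pairs $(i,\nu)$, we see that no point of $\R^{2e}$ is within $7s$ of more than $2e/(e/4)=8$ of the sets $Y_\nu$.

Translate, and apply Lemma \ref{lem_stack} in the variables $(z_l,(z_i)_{i\neq l})$. Each part of $F_0$ then has $N_0$ disjoint copies. The variable $\zeta$ has not been touched, and the support has grown by less than $50s\leq1/K$ in each coordinate. So the sum of the copies belongs to $\mathcal F(k-1,l,20s)$. By induction and Lemma \ref{lem_rules}(3), each part of $F_0$ is $(a_{k-1}(20s)/N_0,\ b_{k-1}+12N_0)$-light.

By \eqref{eq:cut} and Lemma \ref{lem_rules}, the function $\theta u$ is $(a,b_k)$-light, with
$$a=\frac{400}{N_0}\,a_{k-1}(20s)+2\,a_{k-1}(s/8)=\Big(\frac14+\frac14\Big)a_{k-1}(s)=a_k(s).$$
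This proves the Claim.

\step{Step 4: Conclusion.}
There is an integer $B$, depending only on $m$, such that $b_K\leq B^K$ for large $K$. Put $T=(2B)^K$, and choose $f\in\mathcal F(K,1,2\sigma)$ equal to $1$ on $\Sigma$. By the Claim, there is a chain of height at most $C^K$ from $T\beta f$ to $c\beta$, where
$$c\leq25600\cdot2^{-K}T+B^K=25601\,B^K.$$
The region $\Omega(T\beta f)$ contains $[0,T]\times[\frac14,\frac34]\times\Sigma$. Lemma \ref{lem_graph} maps this set into $[-1,2c]\times[0,1]\times\bar O$.

Since $2c+1<2^{16}B^K$, the interval $[0,T]$ contains $N$ disjoint translates of $[-1,2c]$. We compose with the corresponding translations in $p$, cut off in a cube of size $C^K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_killer}]
Let $g$ be a killer of mesh $\delta$. After permuting the factors, we may assume that the distinguished factor $z_i$ in the definition of a killer is the $\zeta$-plane. Let $K=\lfloor\eps\log_2(1/\delta)\rfloor$, where $\eps>0$ is a small constant to be fixed below. Put $\ell=64^K\delta$, so that $\delta=\sigma\ell$. For small $\eps$ and $\delta$, we have $\delta^{3/2}\leq\frac128^{-K}\sigma\ell$.

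Tile $\R^{2m}$ by translates of
$$\ell\cdot\big([0,T]\times[\tfrac14,\tfrac34]\times[-1,1]^{2m-2}\big),$$
which we call \emph{blocks}. Their faces lie in $W_{2\delta}$. Hence $g=\sum g_b$, where $g_b$ is supported in the interior of the block $b$. We discard the blocks with $g_b=0$.

Let $b^+$ be the corresponding translate of $\ell\cdot([0,T]\times[0,1]\times\bar O)$. The blocks fall into $C$ classes, in each of which the sets $b^+$ are disjoint. Costs add up in a sum of commuting functions. So, at the price of a factor $C$, we may assume that all the sets $b^+$ are disjoint.

Rescale Proposition \ref{prop_copies} by $\ell$. For each $b$, we obtain maps $\Psi_{b,1},\dots,\Psi_{b,N}$ which send $\supp g_b$ to disjoint subsets of $b^+$. They are supported in an open cube of side $C^K\ell$ containing $b$.

We need control of their Hofer norms. Let $\vartheta^s$, $s\in[0,1]$, be a cut-off translation such that $\vartheta^1$ displaces this cube. The isotopy
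$$\Psi^s_{b,\nu}=\Psi_{b,\nu}\,\vartheta^s\,\Psi_{b,\nu}^{-1}\,(\vartheta^s)^{-1}$$
starts at the identity, and $\Psi^1_{b,\nu}=\Psi_{b,\nu}$ on the cube. After enlarging $C$, it is supported in a cube $\hat b$ of side $C^K\ell$, and its Hamiltonian is bounded by $C^K\ell^2$.

Divide the blocks into $M\leq C^K$ families, in each of which the cubes $\hat b$ are disjoint. For the $\mu$-th family, let $g_\mu=\sum g_b$ and $\Psi^s_{\mu,\nu}=\prod\Psi^s_{b,\nu}$. Because the supports are disjoint, the Hamiltonian of $\Psi^s_{\mu,\nu}$ is still bounded by $C^K\ell^2$, however many blocks the family contains. Define, with the factors in any fixed order,
$$\Theta_s^\tau=\prod_{\mu=1}^M\prod_{\nu=1}^N\Psi^s_{\mu,\nu}\,\phi_{g_\mu}^{\tau/N}\,(\Psi^s_{\mu,\nu})^{-1}.$$
Then $\Theta^\tau_0=\phi^\tau_g$ and $\Theta_1^\tau=\phi_G^\tau$, where
$$G=\frac1N\sum_{b,\nu}g_b\circ\Psi_{b,\nu}^{-1}.$$
The summands have disjoint supports, so $|G|\leq1/N$.

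The path
$$s\mapsto\Theta_0^\tau\,(\Theta_s^\tau)^{-1}\,\phi_G^{s\tau}$$
joins the identity to $\phi_g^\tau$, and it is constant when $\tau=0$. Let $S^\tau$ be its compactly supported Hamiltonian. It depends smoothly on $\tau$, vanishes for $\tau=0$, and is supported in $\bigcup\hat b$. Moreover,
$$|S^\tau|\leq2MN\,C^K\ell^2+\frac1N .$$

Recall that $\ell=64^K\delta$ and $N=2^{K-16}$. Enlarging $C$ once more, we conclude that $g$ is $(C^K\delta+C2^{-K})$-cheap near its support. Finally, fix $\eps\in(0,\frac12)$ so small that $C^K\leq\delta^{-1/2}$. The cost is then at most $\delta^{1/2}+2C\delta^\eps$. For small $\delta$, this is less than $\delta^\alpha$ with $\alpha=\eps/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} A.~Banyaga. Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique. \emph{Comment. Math. Helv.} 53 (1978).

\bibitem{CGHMSS} D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y.~Mak, S.~Seyfaddini, and I.~Smith. Quantitative Heegaard Floer cohomology and the Calabi invariant. arXiv:2105.11026.

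\bibitem{Ed} O.~Edtmair. Disk-like surfaces of section and symplectic capacities. \emph{Geom. Funct. Anal.} 34 (2024).

\bibitem{EH} I.~Ekeland and H.~Hofer. Symplectic topology and Hamiltonian dynamics. \emph{Math. Z.} 200 (1989).

\bibitem{EP} Y.~Eliashberg and L.~Polterovich. Bi-invariant metrics on the group of Hamiltonian diffeomorphisms. \emph{Internat. J. Math.} 4 (1993).

\bibitem{FS} U.~Frauenfelder and F.~Schlenk. Hamiltonian dynamics on convex symplectic manifolds. \emph{Israel J. Math.} 159 (2007).

\bibitem{Gu} L.~Guth. Symplectic embeddings of polydisks. \emph{Invent. Math.} 172 (2008).

\bibitem{HZ} H.~Hofer and E.~Zehnder. \emph{Symplectic invariants and Hamiltonian dynamics}. Birkh\"auser, 1994.

\bibitem{HLS} V.~Humili\`ere, F.~Le~Roux, and S.~Seyfaddini. Towards a dynamical interpretation of Hamiltonian spectral invariants on surfaces. arXiv:1502.03834.

\bibitem{LM1} F.~Lalonde and D.~McDuff. The geometry of symplectic energy. \emph{Ann. of Math.} 141 (1995).

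\bibitem{LM2} F.~Lalonde and D.~McDuff. Hofer's $L^\infty$-geometry: energy and stability of Hamiltonian flows, II. \emph{Invent. Math.} 122 (1995).

\bibitem{LR} F.~Le~Roux. Simplicity of $\mathrm{Homeo}(\mathbb D^2,\partial\mathbb D^2,\mathrm{Area})$ and fragmentation of symplectic diffeomorphisms. \emph{J. Symplectic Geom.} 8 (2010).

\bibitem{MS} D.~McDuff and D.~Salamon. \emph{Introduction to symplectic topology}. Oxford University Press, second edition, 1998.

\bibitem{OS} E.~Opshtein and F.~Schlenk. Liouville polarizations and the rigidity of their Lagrangian skeleta in dimension 4. arXiv:2407.09408.

\bibitem{PS} L.~Polterovich and E.~Shelukhin. Lagrangian configurations and Hamiltonian maps. arXiv:2102.06118.

\bibitem{Se} S.~Seyfaddini. Spectral killers and Poisson bracket invariants. arXiv:1405.3807.

\bibitem{Si} J.-C.~Sikorav. \emph{Syst\`emes hamiltoniens et topologie symplectique}. ETS Editrice, Pisa, 1990.

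\bibitem{Ta} S.~Tanny. A max inequality for spectral invariants of disjointly supported Hamiltonians. \emph{J. Symplectic Geom.} 20 (2022).

\bibitem{Vit92} C.~Viterbo. Symplectic topology as the geometry of generating functions. \emph{Math. Ann.} 292 (1992).

\bibitem{Vit22} C.~Viterbo. On the supports in the Humili\`ere completion and $\gamma$-coisotropic sets. arXiv:2204.04133.

\end{thebibliography}

\end{document}
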